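# Spectra of Random Quantum Operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the superoperator Φ of a random quantum operation on an $N$-level system, generated by a Haar-distributed interaction with an environment of dimension $M$. We prove that the eigenvalues of $\sqrt M\,\Phi$ obey the circular law whenever $M$ grows with $N$, however slowly. For the flat measure, $M=N^2$, this law was conjectured by Bruzda, Cappellini, Sommers and Życzkowski. For each fixed $M\ge2$ we show that a limiting eigenvalue distribution also exists and identify it as a Brown measure. In all cases the subleading eigenvalue satisfies $\sqrt M\,|z_2|\to1$, so a generic operation relaxes at the rate $\frac12\ln M+o(1)$.

---

An open quantum system which undergoes the same noisy evolution at every time step forgets its initial state. The decay rates and frequencies of this process are encoded in the spectrum of a non-Hermitian superoperator. When the interaction is complicated, it is natural to ask what this spectrum looks like for an operation drawn at random.

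Bruzda, Cappellini, Sommers and Życzkowski [1] introduced the standard ensemble for this purpose, studied further in [2, 3]. Guided by heuristics and numerics, they conjectured that for $M=N^2$ the rescaled superoperator behaves like a real Ginibre matrix, whose eigenvalues fill the unit disk uniformly. They also observed that the subleading eigenvalue scales as $M^{-1/2}$.

Rigorous work has mostly concerned upper bounds on this eigenvalue. González-Guillén, Junge and Nechita [4] proved a spectral gap for fixed $M\ge169$ through singular values, with the right scaling in $M$ but not the sharp constant. Related ensembles are treated in [5]. For mixtures of Haar unitaries, a different ensemble, the sharp upper bound is due to Hastings and Timhadjelt [6, 7]. Limiting eigenvalue distributions were found for self-adjoint channels in [8].

Han [9] and Collins et al. [10] recently proved convergence of the eigenvalue distribution for fixed polynomials in Gaussian matrices. Their linearizations have coefficients of fixed size, whereas both tensor factors of a superoperator grow and depend on the same random variables. To our knowledge the circular law for quantum operations has remained unproved.

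The aim of this work is to establish the limiting distribution and the exact asymptotic spectral radius for every size of the environment. This includes $M=2$, where a matrix with $N^4$ entries depends on only $O(N^2)$ random parameters.

Let us first recall the classical problem. Stochastic matrices obtained by normalizing arrays of independent weights obey the circular law [11]. The counterpart of a small environment is a random walk on a regular directed graph of fixed degree, for which the limiting law was established only recently by He and Huang [12]. In both cases the main task is to control the small singular values of the shifted matrix.

In the quantum case let $V:\mathbb C^N\to\mathbb C^M\otimes\mathbb C^N$ be a Haar isometry with square blocks $A_1,\dots,A_M$. The random operation of [1] is
$$\Phi(\rho)=\mathrm{Tr}_M(V\rho V^\dagger)=\sum_iA_i\rho A_i^\dagger,\qquad \Phi=\sum_iA_i\otimes\bar A_i .$$
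Order its eigenvalues as $1=z_1\ge|z_2|\ge\dots\ge|z_{N^2}|$. Put $X=\sqrt M\,\Phi$, and let $X_0$ be its restriction to the invariant subspace of traceless matrices. The eigenvalue distribution of $X_0$ is
$$\mu_N=\frac1{N^2-1}\sum_{j\ge2}\delta_{\sqrt M z_j}.$$

We write $\mathrm{tr}$ for the normalized trace, $\|Y\|_{\rm HS}^2=\mathrm{Tr}\,Y^\dagger Y$ and $\|Y\|_2^2=\mathrm{tr}\,Y^\dagger Y$. The operator norm is $\|\cdot\|$, with superoperators acting on Hilbert–Schmidt space. For a projector $q$ we put $q^\perp=1-q$. The abbreviation *whp* means with probability tending to one as $N\to\infty$. Constants $C,c>0$ are independent of $N$ and $M$, but may depend on a fixed shift $z\ne0$.

Our main result is the following **circular law for quantum operations**.

**Theorem.** *Assume that*

*a) $M=M(N)\ge2$ is an arbitrary sequence.*

*Then*

*i) $\sqrt M\,|z_2|\to1$ in probability;*

*ii) for every $\varepsilon>0$ there is $C_\varepsilon$ such that whp $\|X_0^k\|\le C_\varepsilon(1+\varepsilon)^k$ for all $k\ge0$.*

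*If in addition*

*b) $M\to\infty$, then*

*iii) $\mu_N$ converges weakly in probability to the uniform measure on the unit disk.*

*If instead*

*c) $M$ is constant, then*

*iv) $\mu_N$ converges weakly in probability to the Brown measure $\mu^{(M)}$ of*
$$x=\sqrt M\sum_{i=1}^Ma_i\otimes a_i,\qquad a_i=c_i\Big(\sum_jc_j^*c_j\Big)^{-1/2},$$
*where the $c_i$ are free circular elements of a tracial von Neumann algebra $(\mathcal A,\tau)$. This measure is rotation invariant, and the outer radius of its support equals one.*

The Brown measure is characterized by $\int\ln|z-w|\,d\mu^{(M)}(w)=(\tau\otimes\tau)\ln|x-z|$ [13].

The proof takes seven lemmas. The first gives (ii), and the second shows that Φ enlarges every subspace. This expansion then controls both the least singular value of $X-z$ (Lemmas 3 and 4) and the number of its small singular values (Lemmas 5 and 6). The last lemma compares $X_0$ with a real Ginibre matrix.

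We use the representation
$$A_i=M^{-1/2}G_iW^{-1/2},\qquad W=\frac1M\sum_iG_i^\dagger G_i,\tag{1}$$
where the $G_i$ are independent complex Ginibre matrices with entries of variance $1/N$. The singular values of a standard complex Gaussian $m\times N$ matrix, $m\ge N$, lie within $1.1\sqrt N$ of $\sqrt m$ with probability at least $1-Ce^{-cN}$ [14].

We begin with a comparison of moments. Bordenave and Collins [15] bounded Haar moments by Gaussian ones. Here an inverse Wishart factor gives an exact domination and reduces $M$ Kraus operators to one.

**Lemma 1.** *Conclusion (ii) holds.*

**Proof.** Let $\Pi(Y)=(\mathrm{tr}\,Y)1$ and $\hat X=(1-\Pi)X$, which agrees with $X_0$ on traceless matrices. Put $n=MN$. For $p\le n$ the Weingarten formula [16] gives
$$\mathbb E\prod_{j=1}^pX_{x_jx_j',\,y_jy_j'}=\sum_{\sigma,\pi\in S_p}M^{p/2+\#\sigma}\,\mathrm{Wg}(\sigma^{-1}\pi,n)\,\delta_\sigma(x,x')\,\delta_\pi(y,y'),\tag{2}$$
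where $\#\sigma$ counts cycles and $\delta_\sigma(x,x')=\prod_j\delta_{x_jx'_{\sigma(j)}}$.

Let Γ be a standard complex Gaussian $(N+n)\times N$ matrix and $\Sigma=n(\Gamma^\dagger\Gamma)^{-1}$. The inverse Wishart formula [17], together with $(-1)^p\mathrm{Wg}(\pi,-n)=|\mathrm{Wg}(\pi,n)|$, reads
$$\mathbb E\prod_j\Sigma_{y_jy'_j}=n^p\sum_\pi|\mathrm{Wg}(\pi,n)|\,\delta_\pi(y,y').$$
Take an independent copy $G$ of $G_1$ and set
$$B=G\Sigma^{1/2},\qquad\mathcal B(Y)=BYB^\dagger,\qquad\mathcal K_0(Y)=\mathcal B(Y)-\mathrm{tr}(\Sigma Y)1 .$$
The subtracted term is the mean over $G$. By Wick's formula the moments of $\mathcal K_0$ are therefore given by (2) with the coefficient replaced by $M^p|\mathrm{Wg}(\sigma^{-1}\pi,n)|$, and with σ restricted to permutations without fixed points.

Applying $1-\Pi$ to each factor in (2) also removes every σ with a fixed point. The remaining ones have $\#\sigma\le p/2$, and the entries of $1-\Pi$ are bounded in modulus by those of $1+\Pi$. Hence every moment of order $p\le n$ of the entries of $\hat X$ is bounded in modulus by the same moment of $\mathcal K=(1+\Pi)\mathcal K_0$. For both maps, conjugating an entry only exchanges primed and unprimed indices. Consequently
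$$\mathbb E\|\hat X^k\|^{2l}\le\mathbb E\,\mathrm{Tr}(\mathcal K^k\mathcal K^{\dagger k})^l\le N^2\,\mathbb E\|\mathcal K^k\|^{2l},\qquad 2kl\le n.\tag{3}$$

Now $\mathcal K=\mathcal B+\mathcal F$, where $\mathcal F(Y)=\mathrm{tr}((B^\dagger B-2\Sigma)Y)1$ has rank one. Thus
$$\mathcal K^k=\mathcal B^k+\sum_{i+j+m=k-1}d_m\mathcal B^i\mathcal F\mathcal B^j,\qquad\sum_md_mw^m=\Big(1-\sum_j\gamma_jw^{j+1}\Big)^{-1},$$
with $\gamma_j=\mathrm{tr}((B^\dagger B-2\Sigma)B^jB^{\dagger j})$.

Passing to subsequences, assume that $M$ is constant or diverges. By [18], traces and norms of polynomials in $G,G^\dagger,\Sigma^{1/2}$ converge to those in $c_1,c_1^*,s$. Here $s\ge0$ is free from $c_1$, with $\tau(s^2)=1$ and $\|s\|\le3$.

The element $b=c_1s$ is $R$-diagonal, so $\|b^j\|\le(j+1)\|b\|\,\|b\|_2^{j-1}\le6(j+1)$ by [19]. Moreover $\tau(s^2b^jb^{*j})=\tau(b^jb^{*j})=1$, because only the nested pairing is noncrossing. Hence $\gamma_j\to-1$, and $\sum d_mw^m\to1-w$ coefficientwise. Since $\|\mathcal B^j\|=\|B^j\|^2$, for each fixed $k$ we get whp $\|\mathcal K^k\|\le C(k+1)^5$, with $C$ absolute.

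On the set where $\|G\|\le3$ and the singular values of $\Gamma/\sqrt n$ lie in $[1/3,3]$, the norm $\|\mathcal K^k\|$ is Lipschitz in $(G,\Gamma/\sqrt n)$, with a constant depending only on $k$. Gaussian concentration for a Lipschitz extension shows that our bound, with $C$ doubled, fails with probability at most $Ce^{-c_kN}$.

Take $l=\lceil\ln N\rceil$. The tail estimate $\mathbb P(\|\Sigma\|\ge t)\le(C/t)^{n+1}$ [20] gives $\mathbb E\|\mathcal K^k\|^{4l}\le C^{kl}$, so the exceptional event is negligible in (3). Markov's inequality yields whp $\|X_0^k\|\le C(k+1)^5$ for each fixed $k$. Choose $k$ with $C(k+1)^5\le(1+\varepsilon)^k$ and use submultiplicativity. □

**Lemma 2.** *Whp $\|\Phi(1)\|\le C$, and for every projector $q$ with $\varrho=\min(\mathrm{tr}\,q,\mathrm{tr}\,q^\perp)>0$ the matrix $q+\Phi(q)$ has at least $N(\mathrm{tr}\,q+c\varrho)$ eigenvalues not smaller than $c\varrho$.*

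**Proof.** The first claim follows from (1). Fix $q$ of rank $r$, put $s=N-r$, and let
$$f(q)^2=\mathrm{Tr}\,q^\perp\Phi(q)=\|(1\otimes q^\perp)Vq\|_{\rm HS}^2 .$$
On the range of $q$, the isometry $V$ is distributed as the polar factor of a standard Gaussian $MN\times r$ matrix Γ. It is independent of the event $\|\Gamma\|\le3\sqrt{MN}$, whose probability exceeds $1/2$. The squared norm of an $Ms\times r$ block of Γ is a sum of $Mrs$ exponential variables, so
$$\mathbb P\big(f(q)\le\varepsilon\sqrt{rs/N}\big)\le2(9e\varepsilon^2)^{Mrs}.$$

Projectors of rank $r$ have an $\varepsilon/8$-net in operator norm with at most $(C/\varepsilon)^{2rs}$ points [21]. Moving to the net changes $f$ by at most $\frac\varepsilon2\sqrt{rs/N}$. As $M\ge2$, the union bound is at most $2\sum_r(C\varepsilon^2)^{rs}$, which tends to zero for small fixed ε. Thus whp $\mathrm{tr}\,q^\perp\Phi(q)\ge c_0\varrho$ for all $q$.

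Since $\|\Phi(q)\|\le C$, the spectral projector $e$ of $q^\perp\Phi(q)q^\perp$ on $[c_0\varrho/2,\infty)$ has $\mathrm{tr}\,e\ge c\varrho$. For $v=v_1+v_2$ with $v_1\in\mathrm{ran}\,q$ and $v_2\in\mathrm{ran}\,e$,
$$\tfrac12c_0\varrho\|v_2\|^2\le\|\Phi(q)^{1/2}v_2\|^2\le2\langle v,\Phi(q)v\rangle+C\|v_1\|^2 .$$
Hence $\langle v,(q+\Phi(q))v\rangle\ge c\varrho\|v\|^2$, and the min–max principle applies. □

Let $\mathcal G$ be the event that the conclusions of Lemma 2 hold and that (ii) holds with $\varepsilon=1/20$. It occurs whp. On $\mathcal G$ the map $\Phi^k$ has norm at most $C(3/4)^k$ on traceless matrices. Summing the geometric series, we get for all $Y$ and $k$
$$\|Y\|_{\rm HS}\le C\big(\|Y-\Phi(Y)\|_{\rm HS}+|\mathrm{Tr}\,Y|\big),\qquad\|\Phi^k(1)\|_2\le C.\tag{4}$$

We turn to the least singular value. Let θ be an independent uniform angle. For an anti-Hermitian ξ of size $MN$, let $\partial_\xi$ be the derivative along $V\mapsto e^{s\xi}V$. Let $\mathcal D$ consist of $\partial_\theta$ and of the $\partial_\xi$ with ξ equal to $iE_{pp}$, $E_{pq}-E_{qp}$ or $i(E_{pq}+E_{qp})$, $p<q$, where $E_{pq}$ are matrix units. We need a crude form of the classical estimates of Boole and Cartan for logarithmic derivatives.

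**Lemma 3.** *Let $f$ be a polynomial of degree at most $d$ in $V,\bar V,e^{i\theta}$ with values in any finite-dimensional Hilbert space. For $\partial\in\mathcal D$ and $\lambda>0$,*
$$\mathbb P(\|\partial f\|>\lambda\|f\|)\le Cd^2/\lambda .$$

**Proof.** The flow of ∂ is $2\pi$-periodic and preserves the measure. On an orbit a scalar $f$ is a trigonometric polynomial of degree at most $d$. Unless it vanishes identically, $|f'/f|\le d+\sum_j|e^{is}-w_j|^{-1}$, with at most $2d$ roots $w_j$. For $\lambda\ge2d$ this exceeds λ only within distance $4d/\lambda$ of a root, which proves the scalar case.

For vector-valued $f$ take an independent standard complex Gaussian vector γ. Wherever $\|\partial f\|>\lambda\|f\|$, we have $|\langle\gamma,\partial f\rangle|>\frac\lambda4|\langle\gamma,f\rangle|$ with probability at least $e^{-1/4}-e^{-4}$. Apply the scalar case. □

We now show that an approximate null vector of $X-z$, regarded as a matrix, must be well conditioned, and that a well conditioned one cannot exist. A related dimension count, based on irreducibility of coefficients of fixed size, appears in [9].

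**Lemma 4.** *Suppose $M\le N^a$ for a fixed $a$. For almost every $z$, whp $s_{\min}(X-z)\ge\exp(-C\ln^2N)$.*

**Proof.** Fix $|z|>0$, put $\zeta=|z|e^{i\theta}/\sqrt M$ and $L=\Phi-\zeta$, and let $\sigma=s_{\min}(L)$, which is almost surely positive. In this proof matrix norms are Hilbert–Schmidt norms, and $u\lesssim v$ or $u=O(v)$ means $\|u\|\le N^Cv$.

*An approximate null vector.* For indices α, β of the matrix $L$ define
$$Y=\frac{\mathrm{adj}(L)\,e_\beta}{\mathrm{adj}(L)_{\alpha\beta}},\qquad\kappa=\frac{\det L}{\mathrm{adj}(L)_{\alpha\beta}},\qquad\text{so that}\quad L(Y)=\kappa e_\beta .$$
Regard $Y$ as an $N\times N$ matrix. Let $f_t$ be the exterior product of the columns of $J=\binom{Y}{t1}$. Each of $Y,\kappa,f_t$ is a polynomial divided by a scalar polynomial, with degrees at most $2N^3$. By Lemma 3, outside an event of probability $N^{-2}$,
$$\|\partial Y\|\lesssim\|Y\|,\qquad|\partial\kappa|\lesssim|\kappa|,\qquad\|\partial f_t\|\lesssim\|f_t\|\tag{5}$$
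for all $\partial\in\mathcal D$, all $t\in\{1,N^{-1},\dots,N^{-N}\}$ and all α, β with nonzero denominator.

Assume (5) and $\mathcal G$, and choose α, β so that $|(L^{-1})_{\alpha\beta}|$ is maximal. Then the largest entry of $Y$ equals one, and $|\kappa|\le N^2\sigma$.

Let $P_J$ project onto the range of $J$. The component of $\partial f_t$ orthogonal to $f_t$ has norm $\|f_t\|$ times
$$\|(1-P_J)\,\partial J\,(J^\dagger J)^{-1/2}\|=t\,\|(YY^\dagger+t^2)^{-1/2}\,\partial Y\,(Y^\dagger Y+t^2)^{-1/2}\|.$$
If $Q_L,Q_R$ project onto the left and right singular vectors of $Y$ with singular values below $t$, it follows that
$$\|Q_L\,\partial Y\,Q_R\|\lesssim t.\tag{6}$$

*A test for annihilators.* Write $\tilde Z=1_M\otimes Z$, $\Phi^*(Z)=V^\dagger\tilde ZV$ and $Z'=\Phi^*(Z)-\zeta Z$. The map $Z\mapsto Z'$ is the transpose of $L$ under the trace pairing. Suppose that $\|Z\|=1$, $\varepsilon\ge\sigma$, and
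$$\|Z'Y\|,\ \|YZ'\|,\ |\mathrm{Tr}\,Z'\partial Y|\lesssim\varepsilon\quad\text{for all }\partial\in\mathcal D.\tag{7}$$
We claim that
$$\|ZY\|,\ \|YZ\|,\ \|\tilde ZVY\|,\ \|YV^\dagger\tilde Z\|\lesssim\varepsilon.\tag{8}$$

Differentiating $L(Y)=\kappa e_\beta$ and pairing with $Z$ gives $\mathrm{Tr}\,Z(\partial L)(Y)=O(\varepsilon)$. For $\partial_\theta$ this says $\mathrm{Tr}\,ZY=O(\varepsilon)$. For $\partial_\xi$ it says $\mathrm{Tr}\,\xi[VYV^\dagger,\tilde Z]=O(\varepsilon)$, and since the ξ form an orthogonal basis, the commutator is $O(\varepsilon)$. Multiplying it by $V$ on the right, or by $V^\dagger$ on the left, and using (7), we find
$$\tilde ZVY=\zeta VYZ+O(\varepsilon),\qquad YV^\dagger\tilde Z=\zeta ZYV^\dagger+O(\varepsilon).\tag{9}$$

Multiplying the first relation by $V^\dagger$ on the left gives $ZY=YZ+O(\varepsilon)$. Multiplying it by $V^\dagger$ on the right and taking $\mathrm{Tr}_M$ gives $Z\Phi(Y)=\zeta\Phi(YZ)+O(\varepsilon)$. As $\Phi(Y)=\zeta Y+O(\sigma)$, the matrix $YZ$ is both traceless and fixed by Φ, up to $O(\varepsilon)$. By (4) it is $O(\varepsilon)$, and (9) yields (8).

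*Growth of the rank.* Let $t_j=N^{-bj}$, with $b$ a large integer, and let $r_j$ count the singular values of $Y$ that are at least $t_j$. Then $r_0\ge1$. Suppose $r_j<N$ and $t=t_{j+1}\ge\max(\sigma,N^{-N})$.

The space $\mathcal Z=\{Z:Z'=Q_RZ'Q_L\}$ has dimension $(N-r_{j+1})^2$. By (6) its unit vectors satisfy (7) with $\varepsilon=t$, so (8) gives
$$\mathrm{Tr}\,Z\big(YY^\dagger+\Phi(YY^\dagger)\big)Z^\dagger\lesssim t^2,\qquad\mathrm{Tr}\,Z^\dagger\big(Y^\dagger Y+\Phi(Y^\dagger Y)\big)Z\lesssim t^2 .$$
By Lemma 2 the two middle factors dominate $cN^{-1}t_j^2e_1$ and $cN^{-1}t_j^2e_2$, for projectors $e_1,e_2$ of rank at least $r_+=r_j+c\min(r_j,N-r_j)$.

The exponents hidden in $\lesssim$ do not depend on $b$. For $b$ large we thus have $\|Ze_1\|,\|e_2Z\|\le1/4$, so the map $Z\mapsto e_2^\perp Ze_1^\perp$ is injective on $\mathcal Z$. Comparing dimensions gives $r_{j+1}\ge r_+$.

Consequently, for some $j\le C\ln N$, either $\sigma>t_j$ or $r_j=N$. In the second case take a unit $Z$ with $\|Z'\|=\sigma$. It satisfies (7) with $\varepsilon=\sigma$, so $t_j\le\|ZY\|\lesssim\sigma$. In both cases $\sigma\ge\exp(-C\ln^2N)$.

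Finally, the probability that (5) fails, averaged over θ, is summable in $N$. It therefore tends to zero for almost every θ. □

To count small singular values we use
$$\varphi_\eta(Y)=\mathrm{tr}\,\frac{\eta^2}{(Y-z)^\dagger(Y-z)+\eta^2},\qquad\eta_N=e^{-\sqrt{\ln N}} .$$
In the next two lemmas assume that
$$M\le\exp(\ln^{3/4}N),\qquad\eta_N\le\eta\le1.\tag{10}$$
Call a quantity *tame* if it is bounded deterministically by $C(M/\eta)^C=N^{o(1)}$. Write $Y\approx Y'$ if $\mathbb E\|Y-Y'\|_2^2\le N^{-1+o(1)}$, uniformly in η. This relation survives multiplication by matrices of tame norm and summation of a tame number of terms.

Let $\langle\cdot\rangle$ be $1/N$ times the partial trace over the first tensor factor. From now on $L=X-z$, and
$$H=(L^\dagger L+\eta^2)^{-1},\qquad R=HL^\dagger,\qquad g=\langle H\rangle,\qquad h=\langle1-LR\rangle,$$
$$u=-z\langle R\rangle,\qquad R_i=\sqrt M\langle(A_i\otimes1)R\rangle,\qquad T=\sum_iR_i\bar A_i .$$
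Since $1-LR=\eta^2(LL^\dagger+\eta^2)^{-1}$, both $\eta^2g$ and $h$ are positive contractions with tame inverses and normalized trace $\varphi_\eta(X)$. The partial traces of $RL$ and $LR$ give
$$T+u+\eta^2g=1,\qquad\sum_i\bar A_iR_i+u+h=1.\tag{11}$$
Further relations follow from the Schwinger–Dyson method, used for Haar unitaries in [6, 22].

**Lemma 5.** *Under (10),*
$$ug\approx gu^\dagger,\qquad u(1-u)\approx|z|^2gh,\qquad(1-T/M)R_i\approx g\bar A_i^\dagger h.\tag{12}$$

**Proof.** Extend $\partial_\xi$ complex linearly in ξ. Split it as $\partial'_\xi+\partial''_\xi$, where $\partial'$ differentiates the first tensor factor and $\partial''$ the second. We let ξ have size $d=MN$, or size $d=N$, in which case it acts on $V$ as $1_M\otimes\xi$.

Let $F$ be one of the three operators on $\mathbb C^d\otimes\mathbb C^N$ specified below, with blocks $F_{pq}$, and write $\partial'_\xi F=\sum F_1(\xi\otimes1)F_2$. We claim that $e=\sum\langle F_1\rangle\langle F_2\rangle\approx0$.

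With $\partial_{pq}=\partial_{E_{pq}}$ we have $\sum_{p,q}(\partial'_{pq}F)_{pq}=N^2e$. Invariance of the Haar measure gives
$$N^2\,\mathbb E\|e\|_2^2=-\mathbb E\sum_{p,q}\mathrm{tr}\big(\partial_{pq}(e^\dagger)F_{pq}\big)-\mathbb E\sum_{p,q}\mathrm{tr}\big(e^\dagger(\partial''_{pq}F)_{pq}\big).$$
Applying $\partial_{pq}$ to $F_1^\dagger$ or $F_2^\dagger$ produces an operator of tame norm and rank at most $N^{1+o(1)}$. Hence $\|\partial_{pq}(e^\dagger)\|_2^2\le N^{-1+o(1)}$. Also $\sum\|F_{pq}\|_2^2\le N^{1+o(1)}$, so the first sum is at most $N^{1+o(1)}$ by Cauchy–Schwarz.

In the second sum fix the environment indices of $p,q$, if present, and call their remaining indices $a,b$. Then $\partial''_{pq}F$ is a sum of a tame number of terms $F'(1\otimes E_{ba})F''$, with tame $F',F''$ independent of $a,b$. Each contributes
$$\frac1N\sum_{a,b,r,\alpha}\big((1\otimes e^\dagger)F'\big)_{(p,\alpha),(r,b)}\,F''_{(r,a),(q,\alpha)} .$$
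Its modulus is at most $N^{-1}\|e\|\,\|F'\|_{\rm HS}\|F''\|_{\rm HS}\le N^{1+o(1)}$. This proves the claim.

For $d=N$ take $F=H$ and $F=R$. Suppressing identity factors,
$$\partial'_\xi H=\bar zH\xi R^\dagger-zR\xi H,\qquad\partial'_\xi R=-R\xi-zR\xi R-\bar zH\xi(1-LR).$$
These give the first two relations.

For $d=MN$ let $\iota_i$ embed $\mathbb C^N$ as the $i$th block, and put $\beta=\sqrt M\sum_j\iota_j^\dagger\otimes\bar A_j$, so that $X=\beta V$. For $F=VR\iota_i^\dagger$,
$$\partial'_\xi F=\xi F-VR\beta\,\xi F-VHV^\dagger\xi\,\beta^\dagger(1-LR)\iota_i^\dagger .$$
Here $\langle1\rangle=M$, $\langle F\rangle=R_i/\sqrt M$, $\langle VR\beta\rangle=T$ and $\langle VHV^\dagger\rangle=g$, while $\langle\beta^\dagger(1-LR)\iota_i^\dagger\rangle=\sqrt M\bar A_i^\dagger h$. This gives the third relation. □

We need not solve these matrix equations. Together with expansion they imply that if $g$ is large on a small subspace, then it is large on almost the whole space.

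**Lemma 6.** *Under (10), $\ \mathbb E\,[\mathbf 1_{\mathcal G}\,\varphi_\eta(X)]\le C\exp(-c\sqrt{\ln(1/\eta)})$.*

**Proof.** Let $\Psi(Y)=\sum\bar A_iY\bar A_i^\dagger$. On $\mathcal G$ this conjugate channel has the same properties as Φ.

*A positive form of the equations.* If a Hermitian matrix is $\approx$ a positive one, its negative part is $\approx0$. By (12), $g^{-1/2}ug^{1/2}$ is $\approx$ its Hermitian part $t_0$. Put $t_1=1-t_0-\eta^2g\approx g^{-1/2}Tg^{1/2}$. Multiplying the last relation of (12) by $\bar A_i$ and summing, we obtain the second of
$$t_0-t_0^2\approx|z|^2g^{1/2}hg^{1/2},\qquad t_1-t_1^2/M\approx g^{1/2}\Psi^*(h)g^{1/2}.$$
The right sides are positive, so the negative parts of $t_0$, $t_1$ and $1-t_1$ are all $\approx0$. Thus $t_1\approx t$ for a matrix $0\le t\le1$. Define
$$m=(1-t/M)^{-1},\qquad P=1+\Psi(g^{1/2}mg^{1/2}),$$
$$K_0=|z|P^{-1/2}g^{1/2},\qquad K_i=P^{-1/2}\bar A_ig^{1/2}\quad(1\le i\le M).$$

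By (12), $R_i\approx g^{1/2}mg^{1/2}\bar A_i^\dagger h$. Then (11) gives $1-u\approx Ph$, and the middle relation of (12) gives
$$u\approx|z|^2gP^{-1},\qquad P^{1/2}hP^{1/2}\approx1-K_0K_0^\dagger.\tag{13}$$
So $K_0\approx K$, where the contraction $K$ is obtained by cutting the singular values of $K_0$ at one. With $k=1-KK^\dagger$ we arrive at
$$t\approx1-K^\dagger K-\eta^2g,\qquad\sum_{i\ge1}K_i^\dagger kK_i\approx t-\frac{t^2}M,\qquad\sum_{i\ge1}K_imK_i^\dagger\le1.\tag{14}$$
By (13) we also have $|z|^2\mathrm{tr}\,gh\approx\mathrm{tr}\,k(1-k)$, and $P-|z|^2g$ is $\approx$ a positive matrix.

Outside an event of probability $N^{-1/4}$, all these relations hold with errors at most $N^{-1/3}$ in $\|\cdot\|_2$. Assume this and $\mathcal G$. Then $\mathrm{tr}\,gh\le C$. Since $P\ge1+\Psi(g)$, we also have
$$P\ge c\,(g+\Psi(g))\tag{15}$$
as quadratic forms on a subspace of codimension at most $N^{1/3}$.

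*Comparison of $P$ and $g$.* Let $n_Y(s)$ be the fraction of eigenvalues of $Y$ that are at least $s$. We claim that for $0<s\le\eta^{-2}$ and $0<\varepsilon\le1$,
$$n_P(s)\le n_g(\varepsilon s)+C\Delta,\qquad\Delta=\sqrt\varepsilon+N^{-1/3}.\tag{16}$$
Let $p$ and $q$ be the spectral projectors of $P$ on $[s,\infty)$ and of $g$ on $[\varepsilon s,\infty)$. Then $\|pKq^\perp\|_2\le C\Delta$ and $\|\eta^2gq^\perp\|\le\varepsilon$. Put
$$t'=q^\perp tq^\perp,\qquad w=q^\perp(1-t'/M)^{-1}q^\perp,\qquad\Omega=\sum_{i\ge1}K_iwK_i^\dagger .$$

The matrix $m^{-1/2}wm^{-1/2}$ is an orthogonal projector, so $w\le m$ and $0\le\Omega\le1$. As $w\le2q^\perp$, we have $\|p\Omega\|^2\le\|p\Omega p\|\le2\varepsilon\|\Psi(1)\|$. Therefore
$$\mathrm{tr}\,k\Omega\le\mathrm{tr}\,kp^\perp+C\Delta=\mathrm{tr}\,p^\perp-\|p^\perp K\|_2^2+C\Delta.\tag{17}$$

On the other hand, (14) and $q^\perp t^2q^\perp=t'^2+q^\perp tqtq^\perp$ give
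$$\mathrm{tr}\,k\Omega\ge\mathrm{tr}\,w(t-t^2/M)-C\Delta\ge\mathrm{tr}\,t'-\frac{\|qtq^\perp\|_2^2}{M-1}-C\Delta .$$
The first relation of (14) implies
$$\mathrm{tr}\,t'\ge\mathrm{tr}\,q^\perp-\|p^\perp Kq^\perp\|_2^2-C\Delta,\qquad\|qtq^\perp\|_2\le\|p^\perp Kq\|_2+C\Delta .$$
Since $M\ge2$, we conclude that $\mathrm{tr}\,k\Omega\ge\mathrm{tr}\,q^\perp-\|p^\perp K\|_2^2-C\Delta$. Comparison with (17) proves (16).

*Iteration.* Put $\delta=\varphi_\eta(X)$ and suppose $\delta\ge N^{-1/4}$. As $0\le\eta^2g\le1$, we have $n_g(\delta/(2\eta^2))\ge\delta/2$.

Let $s\le\eta^{-2}$ be any level with $\varrho=\min(n_g(s),1-n_g(s))\ge\delta/2$. Lemma 2 and (15) give $n_P(c\delta s)\ge n_g(s)+c\varrho-N^{-2/3}$. Applying (16) with ε a small multiple of $\delta^2$, we get
$$n_g(c'\delta^3s)\ge n_g(s)+c\varrho/2 .$$
After at most $C\ln(2/\delta)$ steps we reach a level $s\ge\eta^{-2}\exp(-C\ln^2(2/\delta))$ with $n_g(s)\ge1-\delta/2$. Then
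$$\delta=\mathrm{tr}\,h\le\delta/2+s^{-1}\mathrm{tr}\,gh,$$
so $s\le C/\delta$. Hence $\ln(1/\eta)\le C\ln^2(2/\delta)$, which is the required bound. The excluded cases add at most $2N^{-1/4}$ to the expectation, and this is absorbed because $\eta\ge\eta_N$. □

For a large environment we use Lindeberg's replacement method, brought to random matrices by Chatterjee [23]. Let Ξ be a real Ginibre matrix of size $N^2-1$ with entries of variance $N^{-2}$.

**Lemma 7.** *For all $M\ge2$, $0<\eta\le1$ and $j=1,2$,*
$$|\mathbb E\,\varphi_\eta(X_0)^j-\mathbb E\,\varphi_\eta(\Xi)^j|\le CM^{-1/2}\eta^{-3}+Ce^{-cN}.$$

**Proof.** The function $\varphi_\eta(Y)\in[0,1]$ equals $\eta\,\mathrm{Im}\,\mathrm{tr}(\mathbf H-i\eta)^{-1}$, where $\mathbf H$ is the Hermitian dilation of $Y-z$. It is therefore $\eta^{-1}$-Lipschitz for $\|\cdot\|_2$, and the third derivative of $\varphi_\eta^j$ in a direction $D$ is at most $C\eta^{-3}\|D\|^3$.

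By (1), $X=X'(W^{-1/2}\otimes\bar W^{-1/2})$ with $X'=M^{-1/2}\sum G_i\otimes\bar G_i$. We have $\mathbb E\|(1-\Pi)X'\|_2^2\le1$, and $\|W^{-1/2}-1\|\le CM^{-1/2}$ outside an event of probability $Ce^{-cN}$. Within the stated error we may thus replace $X_0$ by the compression of $X'$ to traceless matrices.

In an orthonormal basis $\lambda^a$ of traceless Hermitian matrices, the entries $\mathrm{Tr}\,\lambda^aG_i\lambda^bG_i^\dagger$ are real, centered and uncorrelated, with variance $N^{-2}$. These are the first two moments of Ξ. Replace the $M$ summands one at a time by independent copies of $M^{-1/2}\Xi$. Since $\mathbb E\|G_i\|^6+\mathbb E\|\Xi\|^3\le C$, Taylor's formula bounds each change by $CM^{-3/2}\eta^{-3}$. □

**Proof of the Theorem.** Conclusion (ii) is Lemma 1. For (iii) and (iv) we use Girko's criterion [24, Lemma 4.3]. Suppose that for almost every $z$ the singular value distribution $\nu_{N,z}$ of $X_0-z$ converges in probability to a deterministic $\nu_z$, and that the logarithm is uniformly integrable in probability. Then $\mu_N$ converges in probability to the measure μ with $\int\ln|z-w|\,d\mu(w)=\int\ln s\,d\nu_z(s)$ almost everywhere. By passing to subsequences we may assume that $M$ stays in one of the ranges considered below.

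*Convergence of singular values.* If $M\to\infty$, Lemma 7 shows that $\varphi_\eta(X_0)$ has the same deterministic limit as $\varphi_\eta(\Xi)$ for every $\eta\in(0,1]$. So $\nu_z$ is the Ginibre limit, which corresponds to the circular law [24].

If $M$ is constant, (1) and asymptotic freeness [13] show that the $*$-moments of $(A_i)$ converge in probability to those of $(a_i)$, which are real. Normalized traces factorize over tensor products, so the $*$-moments of $X$ converge to those of $x$. Removing one dimension does not affect the limit, and $\nu_z$ is the distribution of $|x-z|$.

*Uniform integrability.* Large singular values are excluded by (ii). For small ones we need two facts about Ξ.

First, $\mathbb E\varphi_\eta(\Xi)\le C\eta$ for $\eta\ge N^{-2}$. To see this for small η, delete $k=\lceil\eta N^2\rceil+4$ rows of $\Xi-z$, as in [25]. The squared distance of a remaining row from the span of the other remaining rows stochastically dominates $\chi^2_k/(2N^2)$. The sum of the inverse squared distances equals the sum of the inverse squared singular values. Interlacing gives $(N^2-1)\mathbb E\varphi_\eta(\Xi)\le k+C\eta^2N^4/k$, as claimed.

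Second, there is an absolute $b$ with $\mathbb P(s_{\min}(\Xi-z)\le N^{-b})\le N^{-4}$ for large $N$ [26].

If $M\ge N^{6b+20}$, Lemma 7 at $\eta=N^{-b-2}$ gives $\mathbb E\varphi_\eta(X_0)\le CN^{-4}$, so whp $s_{\min}(X_0-z)\ge\eta$. For smaller $M$ use Lemma 4 and $s_{\min}(X_0-z)\ge s_{\min}(X-z)$. In all cases, whp $s_{\min}(X_0-z)\ge\exp(-C\ln^2N)$.

Similarly, for every $M$,
$$\mathbb E\,[\mathbf 1_{\mathcal G}\,\nu_{N,z}([0,\eta])]\le Ce^{-c\sqrt{\ln(1/\eta)}},\qquad\eta_N\le\eta\le1.\tag{18}$$
Under (10) this follows from Lemma 6 and interlacing. For larger $M$ it follows from Lemma 7 and the first fact. Now, whp,
$$\int_0^{\eta_0}\ln\frac{\eta_0}s\,d\nu_{N,z}(s)\le C\ln^2\!N\;\nu_{N,z}([0,\eta_N])+\int_{\eta_N}^{\eta_0}\nu_{N,z}([0,\eta])\frac{d\eta}\eta .$$
By (18) the expectation of the right side on $\mathcal G$ vanishes as $N\to\infty$ and then $\eta_0\to0$. This proves (iii) and the convergence in (iv).

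*The outer radius for constant $M$.* Multiplying all $c_i$ in the first tensor factor by a phase preserves their distribution, so $\mu^{(M)}$ is rotation invariant. By (ii) it is supported in the unit disk. Suppose that it is supported in a disk of radius $r_0<1$, and fix a real $z\in(r_0,1)$.

The function $f_\eta(w)=(\tau\otimes\tau)\ln(|x-w|^2+\eta^2)$ is subharmonic [13] and radial, hence convex in $\ln|w|$. As $\eta\to0$ it converges to $2\ln|w|$ for $|w|>r_0$. By convexity $zf'_\eta(z)/2\to1$. For fixed η, direct differentiation shows that $zf_\eta'(z)/2$ is the limit in probability of $\mathrm{Re}\,\mathrm{tr}\,u$.

By (13), $\mathrm{tr}\,u\approx\mathrm{tr}\,K_0K_0^\dagger$, and $K_0$ is $\approx$ a contraction. Given $\gamma>0$, we can therefore fix η so small that whp all but $\gamma N$ eigenvalues of $K_0K_0^\dagger=z^2P^{-1/2}gP^{-1/2}$ are at least $z$. This gives $\Psi(g)\le P\le zg+\Lambda$, with $\Lambda\ge0$ of rank at most $\gamma N$. Since Ψ multiplies ranks by at most $M$,
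$$\Psi^k(g)\le z^kg+\Lambda_k,\qquad\Lambda_k\ge0,\qquad\mathrm{rank}\,\Lambda_k\le M^k\gamma N .$$

Fix $\delta\in(0,1)$ and $k$, and take $\gamma=\delta M^{-k}$. Let $q$ project onto the top $\lceil\delta N\rceil$ eigenvectors of $g$, and let $s$ be the least of their eigenvalues. Let $e$ project onto $\ker q\cap\ker\Lambda_k$, so that $\mathrm{tr}\,e^\perp\le3\delta$. From $sq\le g$ and $ege\le s$ we get $e\Psi^k(q)e\le z^k$.

On $\mathcal G$, splitting off the trace of $q$ and using (4) gives $\|\Psi^k(q)\|_2\le C\delta+C(3/4)^k$. Trace preservation and Cauchy–Schwarz now yield
$$\delta\le\mathrm{tr}\,\Psi^k(q)\le z^k+C\sqrt\delta\,\big(\delta+(3/4)^k\big).$$
This is false for δ small and then $k$ large, which completes (iv).

Finally, every sequence $M(N)$ has a subsequence satisfying (b) or (c). Along it the limiting measure gives positive mass to $\{|w|>1-\varepsilon\}$, so whp $\sqrt M|z_2|>1-\varepsilon$. Applied to every subsequence and combined with (ii), this proves (i). □

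Let us note two particular cases. For the flat measure on quantum operations, $M=N^2$, the eigenvalues of $N\Phi$ follow the circular law and the relaxation rate is $-\ln|z_2|=\ln N+o(1)$. This accounts for the slope found numerically in [1] and shows that the additive constant vanishes. For an environment consisting of a single qubit, $|z_2|\to1/\sqrt2$. In every case (ii) also bounds the transient behavior: whp the invariant state ω is unique, and for all states ρ and all times $k$,
$$\|\Phi^k(\rho)-\omega\|_{\rm HS}\le\sqrt2\,C_\varepsilon\Big(\frac{1+\varepsilon}{\sqrt M}\Big)^k .$$

In summary, we have proved the circular law for random quantum operations with any growing environment, found the limiting law for any fixed environment with $M\ge2$, and determined the subleading eigenvalue with its sharp constant. These results establish the global part of the Ginibre conjecture of [1] and extend it beyond the regime in which it was posed. They do not cover local eigenvalue statistics or the distribution of the real eigenvalues, and we have no closed formula for $\mu^{(M)}$.

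---

[1] W. Bruzda, V. Cappellini, H.-J. Sommers and K. Życzkowski, Phys. Lett. A **373**, 320 (2009), arXiv:0804.2361.

[2] R. Kukulski, I. Nechita, Ł. Pawela, Z. Puchała and K. Życzkowski, J. Math. Phys. **62**, 062201 (2021).

[3] Ł. Pawela, Z. Puchała and K. Życzkowski, arXiv:2612.38953.

[4] C. E. González-Guillén, M. Junge and I. Nechita, arXiv:1811.08847.

[5] C. Lancien and P. Youssef, arXiv:2302.07772.

[6] M. B. Hastings, Phys. Rev. A **76**, 032315 (2007).

[7] S. Timhadjelt, arXiv:2406.10029.

[8] C. Lancien, P. Oliveira Santos and P. Youssef, arXiv:2311.12368.

[9] Y. Han, arXiv:2606.01664.

[10] B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan and P. Zhong, arXiv:2611.12785.

[11] C. Bordenave, P. Caputo and D. Chafaï, Probab. Theory Relat. Fields **152**, 751 (2012).

[12] Y. He and J. Huang, arXiv:2609.05297.

[13] J. A. Mingo and R. Speicher, *Free Probability and Random Matrices* (Springer, 2017), Chaps. 4 and 11.

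[14] U. Haagerup and S. Thorbjørnsen, Expo. Math. **21**, 293 (2003).

[15] C. Bordenave and B. Collins, Invent. Math. **237**, 221 (2024).

[16] B. Collins and P. Śniady, Commun. Math. Phys. **264**, 773 (2006).

[17] P. Graczyk, G. Letac and H. Massam, Ann. Statist. **31**, 287 (2003); B. Collins, S. Matsumoto and N. Saad, arXiv:1205.0956.

[18] C. Male, Probab. Theory Relat. Fields **154**, 477 (2012).

[19] U. Haagerup and F. Larsen, J. Funct. Anal. **176**, 331 (2000).

[20] Z. Chen and J. J. Dongarra, SIAM J. Matrix Anal. Appl. **27**, 603 (2005).

[21] S. J. Szarek, Banach Center Publ. **43**, 395 (1998).

[22] A. Guionnet, M. Krishnapur and O. Zeitouni, Ann. of Math. **174**, 1189 (2011).

[23] S. Chatterjee, Ann. Probab. **34**, 2061 (2006).

[24] C. Bordenave and D. Chafaï, Probab. Surveys **9**, 1 (2012).

[25] T. Tao and V. Vu, with an appendix by M. Krishnapur, Ann. Probab. **38**, 2023 (2010).

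[26] T. Tao and V. Vu, Commun. Contemp. Math. **10**, 261 (2008).
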